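# RoCK blocks of Schur algebras are extended zigzag Schur algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kleshchev–Muth conjecture that RoCK blocks of Schur algebras are Morita equivalent to extended zigzag Schur algebras, over every field and at every root of unity. We then express all extension groups between their simple modules in terms of classical Schur algebras of degree at most the weight.

## 1. Introduction

The $q$-Schur algebras are the standard quasi-hereditary covers of the Hecke algebras of symmetric groups. Blocks of equal weight are derived equivalent [CR], so one wants a concrete model for one block of each weight. The natural candidates are the RoCK blocks.

When the weight is smaller than the characteristic, these are modelled by wreath products [CK, CT, CM]. For arbitrary weight, Turner proposed models for both the Hecke algebras and their covers [Tu]. Evseev and Kleshchev proved his conjecture for Hecke algebras [EK2]. For the covers, Kleshchev and Muth introduced the extended zigzag Schur algebras $T(n,d)$ and conjectured that these are the correct models [KM2]. The evidence includes their quasi-heredity and decomposition numbers [KM2] and their Ringel self-duality [KW].

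The algebra $T(n,d)$ is built from the extended Khovanov arc algebra $Z=K^1_{e-1}$. It has an idempotent truncation $\bar T(n,d)$, the Turner double, built from the arc algebra $\bar Z=H^1_{e-1}$. Bowman, De Visscher, Dell'Arciprete, Hazi, Muth and Stroppel proved that $K^m_n$ is an $(|n-m|-1)$-faithful cover of $H^m_n$, and noted the resemblance to the $(p-3)$-faithfulness of Schur algebras [BDD+]. Our main theorem shows that, on RoCK blocks, the second cover is constructed from the first.

Throughout, $\Bbbk$ is any field, $q\in\Bbbk^\times$, and $2\le e<\infty$ is minimal with $1+q+\dots+q^{e-1}=0$. The classical case $q=1$, $e=p$ is included.

**Theorem A.** *Let $n\ge d$. A RoCK block of weight $d$ of $S_q(N,N)$ is Morita equivalent to $T(n,d)$. The equivalence identifies the Schur functor with truncation to $\bar T(n,d)$. Consequently every block of weight $d$ of $S_q(N,N)$ is derived equivalent to $T(n,d)$.*

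We use this model to calculate cohomology. Let $\mathcal P$ be the category of strict polynomial functors in $e$ variables $U_0,\dots,U_{e-1}$ of total degree $d$. These are the modules for a sum of tensor products of classical Schur algebras of degree at most $d$. A partition $\lambda$ with $e$-quotient $(\lambda^0,\dots,\lambda^{e-1})$ gives a simple object $L_\lambda=L_{\lambda^0}\boxtimes\dots\boxtimes L_{\lambda^{e-1}}$ of $\mathcal P$.

Let $E_{ij}$ be the graded vector space with one basis vector in each degree
$$|i-j|+2t,\qquad 0\le t\le e-1-\max(i,j).$$
Let $\bar E_{ij}$ be its quotient in which also $t<\min(i,j)$. For $N\in\mathcal P$ put
$$N_E(U_0,\dots,U_{e-1})=N\Big(\bigoplus_iE_{i0}\otimes U_i,\ \dots,\ \bigoplus_iE_{i,e-1}\otimes U_i\Big).$$
The grading of $E$ gives a decomposition $N_E=\bigoplus_rN_E^r$. Define $N^r_{\bar E}$ in the same way.

**Theorem B.** *Let $\lambda,\mu$ lie in a RoCK block of weight $d$. For every $s\ge0$,*
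$$\operatorname{Ext}^s(L(\lambda),L(\mu))\cong\bigoplus_{r}\operatorname{Ext}^{s-r}_{\mathcal P}\big(L_\lambda,(L_\mu)^r_E\big).$$
*If $\lambda,\mu$ are $e$-restricted and $s\le e-2$, then the Schur functor $f$ maps this group onto*
$$\operatorname{Ext}^s(fL(\lambda),fL(\mu))\cong\bigoplus_{r}\operatorname{Ext}^{s-r}_{\mathcal P}\big(L_\lambda,(L_\mu)^r_{\bar E}\big).$$

The bound $e-2$ is sharp. For RoCK blocks of symmetric groups, $\operatorname{Ext}^1$ was calculated in [GKMM]. The first formula is modelled on that of Chałupnik and Touzé for Frobenius twists [Ch, To], and it yields a quantum version of their formula for simple functors (Corollary 6.4).

The proof of Theorem A identifies the Young modules under the Evseev–Kleshchev equivalence. We use both the existence of that equivalence and two features of its construction, stated in Theorem 4.4. The other ingredient is Ringel duality between adjacent runners of the abacus, an idea due to Turner [Tu].

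**Structure of the paper.** Sections 2 and 3 recall what we need about Schur algebras and RoCK combinatorics. Section 4 introduces $T(n,d)$ and the Evseev–Kleshchev equivalence. Section 5 proves Theorem A, and Section 6 proves Theorem B.

## 2. Background: Schur algebras and Young modules

Our reference for this section is [Do2] and its appendix. All modules are finite dimensional.

### 2.1. The Schur functor

The algebra $S_q(N,N)$ is quasi-hereditary for the dominance order and has a duality fixing the simple modules. We write $L(\lambda)$, $\Delta(\lambda)$ and $P(\lambda)$ for its simple, Weyl and indecomposable projective modules. If $M,M'$ are both projective or both tilting, then
$$\dim\operatorname{Hom}(M,M')=\sum_\lambda(M:\Delta(\lambda))\,(M':\Delta(\lambda)).\tag{2.1}$$

The Schur functor $f$ takes values in modules for the Hecke algebra, which is a symmetric algebra. It is exact, and it is fully faithful on projective modules. Their images are the direct sums of Young modules.

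Tensoring on the right with the natural module gives an exact functor $\tilde F$ that raises $N$ by one. It preserves projective, tilting and $\Delta$-filtered modules, and $f\tilde F\cong Ff$, where $F$ is induction. Projection to blocks decomposes these functors as $\bigoplus\tilde F_i$ and $\bigoplus F_i$, with one summand for each residue. There are exact divided power functors $F_i^{(m)}$ with $F_i^m\cong(F_i^{(m)})^{\oplus m!}$ [CR].

### 2.2. Ringel duality

Let $\Omega$ be a set of weights in a block that is closed upwards. Put $P=\bigoplus_{\lambda\in\Omega}P(\lambda)$ and $\pi=\operatorname{Hom}(P,-)$. Then $\pi$ is a quotient functor to a highest weight category with weights $\Omega$, in which (2.1) again holds.

**Proposition 2.1** ([Do2, Ri]).

1. *The functor $\pi$ kills $\Delta(\lambda)$ for $\lambda\notin\Omega$ and sends the other Weyl modules to standard modules.*
2. *If $Q$ is tilting, then so is $\pi Q$, and $\operatorname{End}(Q)\to\operatorname{End}(\pi Q)$ is surjective.*
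3. *Suppose $\pi Q$ is a full tilting module, meaning that every indecomposable tilting module is a summand. Then $R=\operatorname{End}(\pi Q)$ is quasi-hereditary for the opposite order on $\Omega$, and $\pi Q$ is a full tilting left $R$-module. The simple $R$-module labelled by $\lambda$ is the multiplicity space of the tilting summand of highest weight $\lambda$.*

## 3. Combinatorics

### 3.1. RoCK blocks

Put $I=\{0,\dots,e-1\}$ and $J=I\setminus\{0\}$. We number the runners of the abacus by $I$ **from right to left**. Fix a $d$-Rouquier core $\rho$, that is, a core with a display in which runner $i$ has at least $d-1$ more beads than runner $i+1$.

For $0\le r\le d$, the blocks with core $\rho$ and weight $r$ are called RoCK. We write $\mathcal S_r$ and $\mathcal H_r$ for their module categories over the Schur and Hecke algebras. We identify a partition in such a block with its quotient $(\lambda^0,\dots,\lambda^{e-1})$.

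**Lemma 3.1.** *For $\nu\vdash r\le d$, the partition with quotient $(\nu,\varnothing,\dots,\varnothing)$ is $\rho+e\nu$. These partitions form a set $\Omega_r$ that is closed upwards in the block.*

*Proof.* The $d$ largest beads of $\rho$ lie on runner $0$, which gives the first claim. Suppose $\lambda\trianglerighteq\rho+e\nu$ has core $\rho$. Since $\lambda\supseteq\rho$, comparing the sums of the first $d$ rows gives $\lambda_t=\rho_t$ for $t>d$. So only those $d$ beads have moved. ∎

### 3.2. Characters

Take an alphabet $X_i$ for each $i\in I$, and let $X_{-1}$ be empty. Give the symmetric functions in these alphabets the form for which the products $\mathsf s_\lambda=\prod_i\mathsf s_{\lambda^i}(X_i)$ are orthonormal. For a $\Delta$-filtered $M\in\mathcal S_r$, put $\operatorname{ch}M=\sum_\lambda(M:\Delta(\lambda))\mathsf s_\lambda$.

A *coloured composition* of $r$ is a sequence $\alpha=((m_1,i_1),\dots,(m_l,i_l))$ with $m_t>0$, $\sum m_t=r$ and colours $i_t\in I$. We write concatenation as juxtaposition. Define
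$$\chi_{m,i}=\sum_{a+b=m}\mathsf h_a(X_i)\,\mathsf e_b(X_{i-1}),\qquad\chi_\alpha=\prod_t\chi_{m_t,i_t}.$$

A quotient $\lambda$ may be read as a coloured composition. Order quotients first lexicographically by $(|\lambda^0|,\dots,|\lambda^{e-1}|)$, and then by componentwise dominance. For this order $\prec$,
$$\chi_\lambda\in\mathsf s_\lambda+\sum_{\mu\succ\lambda}\mathbb N\,\mathsf s_\mu.\tag{3.1}$$

Label the residues so that $F_i$ moves a bead from runner $i$ to the next position. For $j\in J$, the *Gelfand–Graev functor* is
$$G_j^{(m)}=F_j^{(m)}\,\big(F_{j+1}^{(m)}\cdots F_{e-1}^{(m)}\big)\,\big(F_{j-1}^{(m)}\cdots F_1^{(m)}\big)\,F_0^{(m)}\colon\ \mathcal H_r\to\mathcal H_{r+m}.$$
For $\alpha$ with colours in $J$, put $G^\alpha=G_{i_l}^{(m_l)}\cdots G_{i_1}^{(m_1)}$. Define $\tilde G^\alpha$ by replacing each $F_i^{(m)}$ with $\tilde F_i^m$. Then
$$f\tilde G^\alpha\cong(G^\alpha f)^{\oplus z_\alpha},\qquad z_\alpha=\prod_t(m_t!)^e.\tag{3.2}$$

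The following is the standard Fock space calculation for RoCK blocks.

**Proposition 3.2** ([CT, LM, JLM]). *If $M\in\mathcal S_r$ is $\Delta$-filtered and $r+|\alpha|\le d$, then $\operatorname{ch}\tilde G^\alpha M=z_\alpha\chi_\alpha\operatorname{ch}M$.*

**Corollary 3.3.** *If $P\in\mathcal S_r$ is projective and $r+|\alpha|\le d$, then $G^\alpha fP\cong fP'$ for a projective $P'$ of character $\chi_\alpha\operatorname{ch}P$. If $P$ is also tilting, then so is $P'$.*

*Proof.* Since $f$ is fully faithful on projectives, the decomposition (3.2) lifts to $\tilde G^\alpha P\cong P'^{\oplus z_\alpha}$. ∎

## 4. The extended zigzag Schur algebras

### 4.1. Definition

The ring $Z$ has a basis consisting of:

- orthogonal idempotents $1_i$ for $i\in I$, in degree $0$;
- arrows $a_{ij}\in1_iZ1_j$ for $|i-j|=1$, in degree $1$;
- cycles $c_j\in1_jZ1_j$ for $j\in J$, in degree $2$.

The only nonzero products of basis elements of positive degree are $a_{ji}a_{ij}=c_j$ for $j\in J$. In particular $a_{01}a_{10}=0$. The arrows are odd. The zigzag algebra $\bar Z$ is the truncation of $Z$ to the vertices in $J$.

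Let $X=X_0\oplus X_1\oplus X_2$ be a graded free abelian group with $X_1$ odd. The invariants in $X^{\otimes r}$ of the signed action of $\mathfrak S_r$ form, for varying $r$, a ring under the shuffle product $*$. Let $\tilde\Gamma X$ be the subring generated by $X_1$, $X_2$ and the $x^{\otimes m}$ with $x\in X_0$. Thus
$$\tilde\Gamma^rX=\bigoplus_{a+b+c=r}\Gamma^aX_0\otimes\Lambda^bX_1\otimes\operatorname{Sym}^cX_2.\tag{4.1}$$
Over $\Bbbk$ we take (4.1) as the definition.

By [KM1], $\tilde\Gamma^rM_n(Z)$ is a subring of $M_n(Z)^{\otimes r}$. Put
$$T(n,r)=\Bbbk\otimes\tilde\Gamma^rM_n(Z),\qquad\bar T(n,r)=\Bbbk\otimes\tilde\Gamma^rM_n(\bar Z).$$
The second algebra is the Turner double [EK1].

Write $\varepsilon_{st}$ for the matrix units. A coloured composition $\alpha$ of $r\le n$ gives an idempotent
$$\xi_\alpha=(\varepsilon_{11}1_{i_1})^{\otimes m_1}*\dots*(\varepsilon_{ll}1_{i_l})^{\otimes m_l}.$$
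Let $\mathcal W_r$ be the category with these $\alpha$ as objects and with $\mathcal W(\alpha,\beta)=\xi_\beta T(n,r)\xi_\alpha$. Let $\bar{\mathcal W}_r$ be the full subcategory with colours in $J$. Both are defined over $\mathbb Z$ and independent of $n\ge r$.

The identity of $T(n,r)$ is a sum of idempotents conjugate to various $\xi_\alpha$. So right $T(n,r)$-modules are the same as contravariant functors on $\mathcal W_r$, and likewise for $\bar T(n,r)$.

Shifting the matrix indices of $y$ and shuffling with $x$ defines a morphism $x\otimes y$ between concatenations, and $(x\otimes y)(x'\otimes y')=\pm xx'\otimes yy'$. Sorting monomials by rows gives
$$\xi_\alpha T(n,r)\cong\bigotimes_t\tilde\Gamma^{m_t}(1_{i_t}Z^n).\tag{4.2}$$
Up to signs, a tensor product of morphisms acts on (4.2) factor by factor.

**Lemma 4.1.** $\dim\mathcal W(\alpha,\beta)=\langle\chi_\alpha,\chi_\beta\rangle$.

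*Proof.* In one alphabet, the pairing of two products of $\mathsf h$'s and $\mathsf e$'s counts non-negative integer matrices with prescribed row and column sums, in which an entry joining an $\mathsf h$ to an $\mathsf e$ is at most $1$.

Expand $\chi_\alpha$ and $\chi_\beta$. Two parts of colour $i$ are joined by one unrestricted entry in $X_i$ and, if $i\in J$, by another in $X_{i-1}$. Parts of adjacent colours are joined by one entry in $\{0,1\}$. These entries are exactly the exponents of $\varepsilon_{st}1_i$, $\varepsilon_{st}c_i$ and $\varepsilon_{st}a_{ij}$ in the monomial basis given by (4.1). ∎

**Lemma 4.2.** *In the full subcategory on compositions of colour $1$, the ideal of morphisms of positive degree is generated by the endomorphisms $c_1\otimes1_\gamma$ of the objects $(1,1)\gamma$.*

*Proof.* A monomial of positive degree has the form $(\varepsilon_{st}c_1)*x$. It is the composite of three morphisms: splitting a part of size one off part $t$, applying $c_1\otimes x$, and merging the part of size one into part $s$. Finally $c_1\otimes x=(1\otimes x)(c_1\otimes1)$. ∎

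### 4.2. The modules $Y_\alpha$

Let $Y_\alpha$ be the restriction of $\mathcal W(-,\alpha)$ to $\bar{\mathcal W}_r$. It is projective if $\alpha$ has colours in $J$.

Form $\hat\alpha$ by replacing each part $(m,0)$ of $\alpha$ with $m$ parts $(1,1)$. For $\alpha=(m,0)$, define $u_\alpha\colon\alpha\to\hat\alpha$ and $v_\alpha\colon\hat\alpha\to\alpha$ by
$$u_\alpha=\varepsilon_{11}a_{10}*\dots*\varepsilon_{m1}a_{10},\qquad v_\alpha=\varepsilon_{11}a_{01}*\dots*\varepsilon_{1m}a_{01}.$$
For general $\alpha$, take tensor products of these, with identities on the parts with colours in $J$.

**Proposition 4.3.** *The module $Y_\alpha$ is isomorphic to the image of $u_\alpha v_\alpha\colon Y_{\hat\alpha}\to Y_{\hat\alpha}$. The functor $\alpha\mapsto Y_\alpha$ on $\mathcal W_r$ is faithful.*

*Proof.* We claim that composing with $u_\alpha$ on the left is injective, and that $v_\alpha\colon Y_{\hat\alpha}\to Y_\alpha$ is surjective. By (4.2), we may assume $\alpha=(m,0)$.

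Since $1_0Z$ has no part of degree two, $\tilde\Gamma^m(1_0Z^n)$ is the whole lattice of invariant tensors. The map given by $u_\alpha$ is
$$\tilde\Gamma^m(1_0Z^n)\subseteq(1_0Z^n)^{\otimes m}\xrightarrow{\ a_{10}^{\otimes m}\ }(1_1Z^n)^{\otimes m}.$$
Multiplication by $a_{10}$ sends the basis $1_0,a_{01}$ to $a_{10},c_1$. Both maps are therefore split injections over $\mathbb Z$, and remain injective over $\Bbbk$.

The part of $\tilde\Gamma^m(1_0Z^n)$ with source in $\bar{\mathcal W}_m$ is $\Lambda^m(a_{01}\Bbbk^n)$. It is spanned by products of $m$ arrows, and each such product is in the image of $v_\alpha$. This proves the claim, and with it the first assertion.

The injectivity argument, with columns in place of rows, shows that $xv_\alpha=0$ implies $x=0$. As $v_\alpha\in Y_\alpha(\hat\alpha)$, faithfulness follows. ∎

### 4.3. The Evseev–Kleshchev equivalence

Cyclotomic KLR algebras provide $\mathbb Z$-forms $R_r$ of our Hecke blocks and of the functors $G^\alpha$ [BK]. Let $D$ be the indecomposable projective module of the matrix ring $R_0$.

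Call $\alpha$ *thin* if all its parts have size one. The morphisms between thin objects of $\bar{\mathcal W}_r$ form the wreath superalgebra $\bar Z\wr\mathfrak S_r$. Let $\sigma_\alpha\colon\alpha\to\alpha^\circ$ be the morphism of degree zero that splits each part $(m,j)$ into $m$ parts $(1,j)$. On that part it is $\varepsilon_{11}1_j*\dots*\varepsilon_{m1}1_j$.

**Theorem 4.4** (Evseev–Kleshchev [EK2, §§7–8]). *For $0\le r\le d$ there are fully faithful functors $\Phi$ from the $\mathbb Z$-form of $\bar{\mathcal W}_r$ to projective $R_r$-modules, with $\Phi(\alpha)=G^\alpha D$, such that $\bigoplus_\alpha\Phi(\alpha)$ is a progenerator. They have the following properties.*

1. *If $w$ is a morphism between thin objects, then $\Phi(w\otimes1_{(1,j)})=G_j^{(1)}\Phi(w)$.*
2. *There are natural transformations $\upsilon_{m,j}\colon G_j^{(m)}\to(G_j^{(1)})^m$ such that $\Phi(\sigma_\alpha)$ is their horizontal composite over the parts of $\alpha$, evaluated at $D$.*

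In [EK2] the functor is constructed in two steps. First the wreath product is identified with a truncation of $R_r$, by formulas for its generators that do not depend on $r$ (see also [Ev]). This is (1). Then the Gelfand–Graev truncations are identified with coloured permutation modules, whose generators are formed part by part. This is (2). Our colour $j$ is their $e-j$, and we absorb their alternating signs into the super convention, as in [EK1].

**Corollary 4.5.** *For every morphism $x$ of $\bar{\mathcal W}_r$ and $r+m\le d$, we have $G_j^{(m)}\Phi(x)=\Phi(x\otimes1_{(m,j)})$.*

*Proof.* The Hom groups are torsion-free, so we may work over $\mathbb Q$, where each $\sigma_\alpha$ is a split monomorphism. Given $x\colon\alpha\to\beta$, choose $w\colon\alpha^\circ\to\beta^\circ$ with $\sigma_\beta x=w\sigma_\alpha$. Write $G'=(G_j^{(1)})^m$ and $\upsilon=\upsilon_{m,j}$. By (2), naturality of $\upsilon$, and (1),
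$$\begin{aligned}
\Phi(\sigma_{\beta(m,j)})\circ G_j^{(m)}\Phi(x)&=G'\Phi(\sigma_\beta x)\circ\upsilon=G'\Phi(w\sigma_\alpha)\circ\upsilon\\
&=\Phi\big((w\otimes1)\sigma_{\alpha(m,j)}\big)=\Phi(\sigma_{\beta(m,j)})\circ\Phi(x\otimes1).
\end{aligned}$$
Now cancel $\Phi(\sigma_{\beta(m,j)})$. ∎

We extend scalars to $\Bbbk$ and use $\Phi$ to identify $\mathcal H_r$ with the contravariant functors on $\bar{\mathcal W}_r$. Thus $Y_\alpha\in\mathcal H_r$ for every coloured composition $\alpha$ of $r$.

**Corollary 4.6.** *For every coloured composition $\alpha$ and $j\in J$ with $|\alpha|+m\le d$, we have $G_j^{(m)}Y_\alpha\cong Y_{\alpha(m,j)}$.*

*Proof.* The functor $G_j^{(m)}$ is exact, so it preserves images. By Corollary 4.5 it sends $u_\alpha v_\alpha$ to $u_{\alpha(m,j)}v_{\alpha(m,j)}$. Apply Proposition 4.3. ∎

## 5. The Morita equivalence

We first identify the Young modules belonging to runner $0$.

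**Proposition 5.1.** *Let $\alpha$ be a composition of $r\le d$ whose parts all have colour $0$. Then $Y_\alpha\cong fP_\alpha$ for a projective $P_\alpha\in\mathcal S_r$ of character $\chi_\alpha$.*

*Proof.* The case $r=0$ is clear, so let $r\ge1$. Take $P$ and $\pi$ as in Section 2.2, for the set $\Omega_r$ of Lemma 3.1.

The module $\Delta(\rho)$ is projective and tilting. By Corollary 3.3, for each $\beta$ with colours in $J$ there is a projective tilting module $Q_\beta$ with $fQ_\beta=Y_\beta$ and character $\chi_\beta$. Since the Hecke algebra is symmetric and $fQ_\beta$ is projective, there are isomorphisms, natural in $\beta$,
$$(fP)(\beta)=\operatorname{Hom}(fQ_\beta,fP)\cong\operatorname{Hom}(fP,fQ_\beta)^*=(\pi Q_\beta)^*.\tag{5.1}$$

The character of $\pi Q_\beta$ is obtained from $\chi_\beta$ by setting $X_j=0$ for all $j\in J$. It is $\mathsf e_\beta(X_0)$ if every part of $\beta$ has colour $1$, and zero otherwise. Let $Q$ be the sum of the $Q_\beta$ over the compositions $\beta$ of $r$ of colour $1$. The leading term of $\mathsf e_\beta$ is $\mathsf s_{\beta'}$, so $\pi Q$ is a full tilting module. Put $A=\operatorname{End}(Q)$ and $R=\operatorname{End}(\pi Q)$. Then $A$ is the algebra of the subcategory in Lemma 4.2.

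*Step 1: the kernel of $A\to R$ is $A_{>0}$.* In weight one there is an exact sequence
$$0\to\Delta_0\to Q_{(1,1)}\to\Delta_1\to0,$$
where $\Delta_i$ has character $\mathsf s_1(X_i)$. The nilpotent endomorphism $c_1$ preserves $\Delta_0$, because $\operatorname{Hom}(\Delta_0,\Delta_1)=0$. It acts on $\Delta_0$ by a scalar, hence by zero. So $c_1$ factors through $\Delta_1$.

By Proposition 3.2, $\tilde G^\gamma\Delta_1$ has no Weyl section in $\Omega_r$. Therefore $\pi\tilde G^\gamma(c_1)=0$. By (3.2), Corollary 4.5 and full faithfulness of $f$ on projectives, $\tilde G^\gamma(c_1)$ is a direct sum of copies of $c_1\otimes1_\gamma$. Lemma 4.2 now shows that $\pi$ kills $A_{>0}$.

The resulting map $A_0\to R$ is surjective by Proposition 2.1(2). It is an isomorphism because
$$\dim R=\sum_{\beta,\gamma}\langle\mathsf e_\beta,\mathsf e_\gamma\rangle=\sum_{\beta,\gamma}\langle\mathsf h_\beta,\mathsf h_\gamma\rangle=\dim A_0.$$

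*Step 2: the two highest weight structures on $R\cong A_0$ agree.* The algebra $A_0$ is Morita equivalent to the classical Schur algebra $S(r,r)$, with $\xi_\beta$ picking out the weight $\beta$.

Consider the simple $R$-module labelled by $\rho+e\nu$. The dimension of its $\beta$-weight space is the multiplicity of the corresponding tilting module in $\pi Q_\beta$. For a partition $\beta$, this is zero unless $\beta\trianglelefteq\nu'$, and is one if $\beta=\nu'$. So the simple module has highest weight $\nu'$. Transposition reverses dominance, so the order in Proposition 2.1(3) is the usual one.

*Step 3.* By (5.1) and Proposition 2.1(3), $fP$ is the inflation of a full tilting module for $A_0$, and it vanishes on objects with a colour other than $1$.

By (4.2), $Y_\alpha$ is the inflation of the $A_0$-module $\Lambda^{m_1}\otimes\dots\otimes\Lambda^{m_l}$. This is a tilting module [Do1]. Hence $Y_\alpha\cong fP_\alpha$, where $P_\alpha$ is a sum of summands of $P$. The character of $P_\alpha$ involves only $X_0$. For every $\beta$ of colour $1$, (2.1) and Lemma 4.1 give
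$$\langle\mathsf e_\beta(X_0),\operatorname{ch}P_\alpha\rangle=\dim Y_\alpha(\beta)=\langle\mathsf e_\beta(X_0),\chi_\alpha\rangle.$$
Therefore $\operatorname{ch}P_\alpha=\chi_\alpha$. ∎

The degree zero part $T_0$ of $T=T(n,d)$ is $\Gamma^d(M_n(\Bbbk)^I)$. For $n\ge d$ its module category is $\mathcal P$ [FS]. The simple $T$-modules are thus the inflations of the $L_\lambda$.

**Theorem 5.2.** *For $n\ge d$, the category $\mathcal S_d$ is equivalent to the category of right $T(n,d)$-modules. The equivalence sends $L(\lambda)$ to $L_\lambda$ and identifies $f$ with truncation to $\bar T(n,d)$.*

*Proof.* Permuting its parts does not change the isomorphism class of an object of $\mathcal W_d$. So we may put the parts of colour $0$ first. Proposition 5.1 and Corollaries 4.6 and 3.3 then give, for every object $\alpha$, a projective $P_\alpha\in\mathcal S_d$ with
$$fP_\alpha\cong Y_\alpha,\qquad\operatorname{ch}P_\alpha=\chi_\alpha.$$

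By Proposition 4.3, the map
$$\mathcal W(\alpha,\beta)\longrightarrow\operatorname{Hom}(Y_\alpha,Y_\beta)\cong\operatorname{Hom}(P_\alpha,P_\beta)$$
is injective. Both sides have dimension $\langle\chi_\alpha,\chi_\beta\rangle$, by Lemma 4.1 and (2.1). So $\alpha\mapsto P_\alpha$ is fully faithful.

By (3.1), the $\chi_\lambda$ form a basis of the space of characters. So do the $\operatorname{ch}P(\mu)$. The matrix of multiplicities of the $P(\mu)$ in the $P_\lambda$ is therefore invertible. In particular $\bigoplus_\alpha P_\alpha$ is a progenerator, which gives the equivalence.

If $\beta$ has colours in $J$, then $fP_\beta$ is projective, so $P_\beta$ is a summand of a sum of copies of tensor space. Hence $\operatorname{Hom}(P_\beta,M)=\operatorname{Hom}(fP_\beta,fM)$ for every $M$, which identifies $f$.

By (3.1) again, the multiplicity matrix is triangular for $\prec$, so its diagonal entries are nonzero. Its entries are the dimensions $\dim\operatorname{Hom}(P_\lambda,L(\mu))$ of the weight spaces of the image of $L(\mu)$. This image thus has highest weight $\mu$. ∎

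Transposition of matrices and arrows identifies left and right $T$-modules. The last assertion of Theorem A follows from the derived equivalences of [CR, §7]. This completes the proof of Theorem A.

## 6. Extensions between simple modules

### 6.1. Linear resolutions

Fix $n\ge d$ and extend the scalars of $Z$ to $\Bbbk$. For an $I$-graded vector space $V$, put
$$VZ=\bigoplus_iV_i\otimes1_iZ,\qquad\mathbf P(V)=\tilde\Gamma^d\big((VZ)^n\big).$$
Choosing a basis of $V$ and using (4.2) shows that $\mathbf P(V)$ is a projective right $T$-module. It is a strict polynomial functor of $V$. For $N\in\mathcal P$, Yoneda's lemma gives
$$\operatorname{Hom}_T(\mathbf P(V),N)=N(V^*).\tag{6.1}$$

The next construction plays the role that Troesch complexes play in [To]. It applies equally to $\bar Z$ and $\bar T$.

**Lemma 6.1.** *Let $(VZ,\partial)$ be a bounded complex whose differential is a matrix with entries of degree one. Suppose that the homology of $X=(VZ)^n$ is $H\oplus H'$, with $H$ coming from $X_0$ and $H'$ from $X_2$. Then $\delta=\partial*1^{\otimes(d-1)}$ makes $\mathbf P(V)$ a complex of $T$-modules with homology*
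$$\bigoplus_b\Gamma^{d-b}H\otimes\operatorname{Sym}^bH'.$$

*Proof.* The map $\delta$ is a left multiplication, so it commutes with the right action of $T$. It is the odd derivation of $\tilde\Gamma X$ extending $\partial$, with $\delta(x^{\otimes m})=\partial x*x^{\otimes(m-1)}$ for $x\in X_0$. Its square vanishes on generators, so $\delta^2=0$.

Choose splittings $X_0=H\oplus B$, $X_1=\partial B\oplus B'$ and $X_2=\partial B'\oplus H'$. As a complex,
$$\tilde\Gamma X=\Gamma H\otimes(\Gamma B\otimes\Lambda\partial B)\otimes(\Lambda B'\otimes\operatorname{Sym}\partial B')\otimes\operatorname{Sym}H'.$$
The two middle factors are tensor products of the complexes
$$x^{\otimes m}\mapsto\partial x*x^{\otimes(m-1)}\qquad\text{and}\qquad y\,(\partial y)^{m-1}\mapsto(\partial y)^m.$$
In every characteristic, each of these has homology $\Bbbk$, in polynomial degree zero. ∎

We use two known facts about the simple modules $L_i$.

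- The algebra $Z$ is Koszul, and $\operatorname{Ext}^*_Z(L_i,L_j)=E_{ij}$ [BS].
- For $e\ge3$, the minimal $\bar Z$-resolution of $L_i$ is linear in homological degrees at most $e-2$, and the next syzygy is the socle of the term in degree $e-2$. In this range $\operatorname{Ext}^*_{\bar Z}(L_i,L_j)=\bar E_{ij}$. These spaces form the preprojective algebra of type $A_{e-1}$, which is generated in degree one [BBK].

### 6.2. The Schur algebra

**Theorem 6.2.** *For all $M,N\in\mathcal P$ and $s\ge0$,*
$$\operatorname{Ext}^s_T(M,N)\cong\bigoplus_r\operatorname{Ext}^{s-r}_{\mathcal P}(M,N^r_E).$$

*Proof.* Regard $V=(\Bbbk^n)^I$ as a semisimple $Z$-module. Its minimal resolution is $(\hat VZ,\partial)$, where $\hat V_j=\bigoplus_iV_i\otimes E_{ij}^*$. By Lemma 6.1, $C=\mathbf P(\hat V)$ is a projective resolution of $\Gamma^d(V^n)=T_0$.

Functoriality in $V$ gives a left action of $T_0$ on $C$. This action commutes with $\delta$. Indeed, after extending the field, $T_0$ is spanned by the $g^{\otimes d}$ with $g\in M_n(\Bbbk)^I$, and each $g$ commutes with $\partial$.

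Take a projective resolution $M_\bullet\to M$ over $T_0$. The total complex of $M_\bullet\otimes_{T_0}C$ is a projective resolution of $M$ over $T$. By (6.1),
$$\operatorname{Hom}_T(M_\bullet\otimes_{T_0}C_r,N)=\operatorname{Hom}_{\mathcal P}(M_\bullet,N_E^r).$$
The entries of $\delta$ have positive degree, so they act as zero on $N$. The total Hom complex is therefore the direct sum of these complexes over $r$. ∎

### 6.3. The Hecke algebra

**Theorem 6.3.** *Suppose that $M,N\in\mathcal P$ do not involve $U_0$, and that $s\le e-2$. Then*
$$\operatorname{Ext}^s_{\bar T}(M,N)\cong\bigoplus_r\operatorname{Ext}^{s-r}_{\mathcal P}(M,N^r_{\bar E}),$$
*and truncation maps $\operatorname{Ext}^s_T(M,N)$ onto this group.*

*Proof.* The case $e=2$ is immediate, so let $e\ge3$. Truncate the minimal $\bar Z$-resolution of $(\Bbbk^n)^J$ after homological degree $e-2$, and let $\bar C$ be the complex given by Lemma 6.1. Place the generators in homological degree $r$ in internal degree $r$. Then $H'$ has homological degree $e-2$ and internal degree $e$.

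Put $B=M_\bullet\otimes_{\bar T_0}\bar C$, and let $K$ be the kernel of $B\to M_\bullet$. By Lemma 6.1, $K$ has no homology below degree $e-2$, and $H_{e-2}(K)$ lies in internal degree $e$. Hence the map
$$\operatorname{Ext}^s_{\bar T}(M,N)\to H^s\operatorname{Hom}_{\bar T}(B,N)$$
is bijective for $s<e-2$. For $s=e-2$ it is injective, and its cokernel embeds in $\operatorname{Hom}(H_{e-2}(K),N)$, which lies in internal degree $-e$.

As in Theorem 6.2, the target is $\bigoplus_r\operatorname{Ext}^{s-r}_{\mathcal P}(M,N^r_{\bar E})$. Its $r$th summand has internal degree $-r$, with $r\le e-2$. So the cokernel is zero, and the formula follows.

For surjectivity, compare the $\bar Z$-resolution of each simple module with the truncation to $J$ of its $Z$-resolution. The comparison maps induce a map of bimodule complexes from $\bar C$ to the truncation of $C$. Under our formulas, truncation on Ext groups is therefore induced by the maps $E_{ij}\to\bar E_{ij}$.

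These maps are surjective, since they are surjective in degrees zero and one, and $\bar E$ is generated in those degrees. They split as maps of graded vector spaces, so $N_E\to N_{\bar E}$ is a split surjection. ∎

Theorems 5.2, 6.2 and 6.3 prove Theorem B.

To see that its bound is sharp, take $d=1$. The group $\operatorname{Ext}^{e-1}_{\bar Z}(L_i,L_{e-i})$ is nonzero in internal degree $-e$. Since $Z$ is Koszul, this class does not come from $Z$.

### 6.4. Arbitrary blocks

**Corollary 6.4.** *Let $\kappa$ be any $e$-core and let $\nu,\eta\vdash d$. Put $E_{00}=\Bbbk[x]/(x^e)$, with $x$ in degree two. Then, for the total grading on the right,*
$$\operatorname{Ext}^*\big(L(\kappa+e\nu),L(\kappa+e\eta)\big)\cong\operatorname{Ext}^*_{S(d,d)}\big(L_\nu,L_\eta(E_{00}\otimes-)\big).$$

*Proof.* For $\kappa=\rho$ this is Theorem B with Lemma 3.1. We show that the left side does not depend on $\kappa$.

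By Steinberg's tensor product theorem [Do2, §3.2], $L(\kappa+e\nu)=X\otimes L(\kappa)$, where $X$ is the Frobenius twist of $L_\nu$. The same theorem shows that $X\otimes-$ preserves the cores of composition factors.

The functor $X\otimes-$ commutes with $\tilde F$. The exact right adjoint $\tilde E$ of $\tilde F$ takes the part of degree one in the last coordinate. All weights of $X$ are divisible by $e$, so $X\otimes-$ also commutes with $\tilde E$. It therefore commutes with each $\tilde F_i$ and $\tilde E_i$.

Suppose that the core $\kappa'$ is obtained from $\kappa$ by adding all $m$ of its addable nodes of one residue $i$. Then $\tilde F_i^mL(\kappa)=L(\kappa')^{\oplus m!}$ and $\tilde E_i^mL(\kappa')=L(\kappa)^{\oplus m!}$. Adjunction gives
$$\operatorname{Ext}^*\big(L(\kappa'+e\nu),L(\kappa'+e\eta)\big)^{\oplus m!}\cong\operatorname{Ext}^*\big(L(\kappa+e\nu),L(\kappa+e\eta)\big)^{\oplus m!}.$$
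Every core is reached from $\varnothing$ by such steps. ∎

**Remark 6.5.** For $q=1$ and $p>3$, Theorem A and [HN] show that $T(n,d)$ is a $(p-3)$-faithful cover of $\bar T(n,d)$ for all $n\ge d$. The case $n=d=1$ is the theorem of [BDD+] for $K^1_{p-1}$. In level two, [BDD+] describes the core blocks by arc algebras. Our results do not address the remaining RoCK blocks in higher levels.
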